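\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title[Linear bounds for special subvarieties]{Linear bounds in the geometric Andr\'e--Oort and Zilber--Pink theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{notations}[theorem]{Notations}
\newtheorem{assumptions}[theorem]{Assumptions}
\newtheorem{assnot}[theorem]{Assumptions and Notations}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sJ}{{\mathcal J}}
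\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\U}{{\mathbb U}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\W}{{\mathbb W}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Fl}{{\rm Fl}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\cD}{\check{D}}
\begin{document}

\begin{abstract}
M\"uller-Stach, Viehweg and Zuo recognized special subvarieties of orthogonal Shimura varieties by means of finitely many special divisors satisfying relative proportionality. We prove a finite criterion which needs no proportionality, and which applies to every Shimura variety and in every codimension. More generally, for a polarized $\Z$-variation of Hodge structures with quasi-finite period map, the families of positive dimensional weakly optimal subvarieties have total degree at most a constant times the logarithmic canonical volume of the base. The constant depends only on the rank. For variations of K3 type it can be chosen to depend only on the dimension of the base and on the defect.
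\end{abstract}
\maketitle

Let $\sM=\Gamma\backslash D$ be a connected Shimura variety, with $\Gamma$ neat, and let $Z\subset \sM$ be a subvariety. Subvarieties will always be closed and irreducible. By the Andr\'e--Oort conjecture, now a theorem \cite{PST}, $Z$ is special once its special subvarieties are Zariski dense. One would like to reach this conclusion from finitely many special subvarieties, their number being read off from the geometry of $Z$. The following result goes in this direction (see also \cite{MZ}).

\begin{theorem}[M\"uller-Stach, Viehweg, Zuo \cite{MVZ}]\label{old}
Let $\sM$ be of type $\SO(n,2)$ and let $Z=\bar Z\setminus S_{\bar Z}$ be non-singular of dimension $d\geq 2$, with $\Omega^1_{\bar Z}(\log S_{\bar Z})$ nef and $\omega_{\bar Z}(S_{\bar Z})$ ample with respect to $Z$. If $Z$ contains $\varsigma(\bar Z)$ non-singular special divisors of type $\SO(d-1,2)$, each satisfying Hirzebruch--H\"ofer proportionality in $Z$, then $Z$ is special.
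\end{theorem}

The number $\varsigma(\bar Z)$ is quadratic in the Picard number and in the number of pairwise intersections of boundary components. Proportionality is a strong hypothesis: it makes $Z$ agree to first order with a totally geodesic subspace along each divisor. We will show that the mere presence of the divisors suffices, if the Picard number is replaced by the volume.

Write $\vol(Z)$ for the volume of $\omega_{\bar Z}(S_{\bar Z})$, where $\bar Z\setminus S_{\bar Z}$ is a desingularization of $Z$ and $S_{\bar Z}$ is a strict normal crossing divisor. If this sheaf is nef, $\vol(Z)$ is its top self-intersection number. The degree $\deg(W)$ of a subvariety is a positive integer, taken with respect to the Griffiths line bundle (see Notations \ref{not}).

\begin{theorem}\label{orth}
For each $d\geq 2$ there is a constant $c(d)$ with the following property. Let $\sM$ be of type $\SO(n,2)$, for any $n$ and $\Gamma$, and let $Z\subset\sM$ be non-singular of dimension $d$ and not special. Then the special subvarieties $W_i$ of $\sM$ which are divisors in $Z$ satisfy
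$$
\sum_i\deg(W_i)\leq c(d)\cdot\vol(Z).
$$
If $d=2$ and $\omega_{\bar Z}(S_{\bar Z})$ is nef, the Euler numbers of $Z$ and of the normalizations $\tilde W_i$ satisfy $\sum_i|e(\tilde W_i)|\leq c\cdot e(Z)$, with an absolute constant $c$.
\end{theorem}

If the constant may depend on $\dim\sM$, no restriction on the type, the codimension or the singularities is needed. Recall that the weakly special subvarieties are the totally geodesic ones, and that those containing a special point are special \cite{Mo}. We call such a subvariety \emph{rigid} if it is not the image of $D_1\times\{{\rm pt}\}$, for a weakly special subvariety uniformized by $D_1\times D_2$ with $\dim D_2>0$.

\begin{theorem}\label{shim}
Let $Z$ be any subvariety of a Shimura variety $\sM$. Those maximal weakly special subvarieties of $Z$ which are rigid and of positive dimension have total degree at most $c\cdot\vol(Z)$, where $c$ depends only on $\dim\sM$. In particular, if $\dim Z\geq2$ and $Z$ contains more than $c\cdot\vol(Z)$ rigid special divisors, then $Z$ is special.
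\end{theorem}

Both theorems are cases of a bound for all unlikely intersections of positive dimension. Let $\V$ be a polarized $\Z$-variation of Hodge structures on a quasi-projective manifold $X$, with unipotent local monodromies, whose period map has discrete fibres. For a subvariety $W\subset X$ let $H_W$ be the connected algebraic monodromy group of $\V$ on the non-singular locus of $W$. It is semisimple, and normal in the generic Mumford--Tate group of $W$ \cite{An}. The periods of a local branch of $W$ lie in a single orbit $\cD_W$ of $H_W(\C)$, which is a flag manifold. The \emph{defect} of $W$ is
$$
\delta(W)=\dim\cD_W-\dim W.
$$
One calls $W$ \emph{weakly optimal} in $Z\supset W$ if every strictly larger subvariety of $Z$ has strictly larger defect. In a Shimura variety, the weakly optimal subvarieties of defect zero are the maximal weakly special subvarieties of $Z$.

Weakly optimal subvarieties can move in families. We say that $W$ is a \emph{fibre} of $W'\supset W$ if, for suitable branches, $\cD_W$ is an orbit of a normal $\Q$-subgroup $N$ of $H_{W'}$. A weakly optimal $W$ is then a component of a fibre of the period map for $H_{W'}/N$. The case $W=W'$ is included.

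\begin{theorem}\label{main}
Write $\V_\R=\W\oplus\U$, where $\U$ has zero Higgs field, and put $r=\rk\,\W$. In each of the cases below there are subvarieties $Z_1,\ldots,Z_t$ of $Z$ with
$$
\sum_{k=1}^t\deg(Z_k)\leq c\cdot\vol(Z),
$$
such that every weakly optimal subvariety of $Z$ of positive dimension is a fibre of one of them. Here $C$ denotes an absolute constant.
\begin{enumerate}
\item[i)] $Z=X$, and $c=\exp(Cr^4)$.
\item[ii)] $X$ is a Shimura variety of dimension $n$ with its adjoint variation, $Z\subset X$ is any subvariety, and $c=\exp(Cn^8)$.
\item[iii)] $Z=X$, the variation $\W$ has weight two and $h^{2,0}=1$, and only subvarieties of defect at most $\delta$ are considered. Then $c$ depends only on $\dim Z$ and $\delta$.
\end{enumerate}
\end{theorem}

Suppose that $\V$ has level at least three, in the sense of \cite{BKU}, and simple adjoint generic Mumford--Tate group. Baldi, Klingler and Ullmo proved that the positive dimensional part of the Hodge locus is then a finite union of strict special subvarieties \cite[Theorem 1.5]{BKU}.

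\begin{corollary}\label{level}
In this situation the components of the positive dimensional Hodge locus have total degree at most $\exp(Cr^4)\cdot\vol(X)$.
\end{corollary}

The finiteness contained in these statements is known. It goes back to Clozel and Ullmo \cite{CU} for strongly special subvarieties, to Daw and Ren \cite{DR} for weakly optimal subvarieties of Shimura varieties, and to \cite{BKU} in general. Daw, Javanpeykar and K\"uhne \cite{DJK} bounded the degrees of non-factor maximal special subvarieties. Binyamini and Daw \cite{BD} bounded the weakly optimal locus by a polynomial in $\deg(Z)$, which depends on equations for $\sM$ and for its connection. The algorithm of Baldi and Urbanik \cite{BU} likewise gives degree bounds in terms of equations for the variation. What is new here is that the bound is linear in an intrinsic invariant of $Z$, with a constant independent of the base, the $\Q$-structure and the level. Linear growth is optimal, and one cannot replace $\vol(Z)$ by $\deg(Z)$ (Remarks \ref{sharp}). We prove nothing about special points, and our constants are large, so the threshold in Theorem \ref{old} can be smaller when that theorem applies.

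As in \cite{BD} and \cite{BU}, we use the Ax--Schanuel theorem to pass to subvarieties of a frame bundle which are tangent to the Gau{\ss}--Manin foliation. Such subvarieties lie in a tangency divisor, as in Salmon's count of the lines on a surface. The difficulty is to repeat this step on the singular and non-reduced loci which arise, without leaving the linear range. We do so in Section \ref{fol} by treating them as limits of reduced complete intersections. This use of deformations and polar varieties is modelled on the multiplicity estimates of Gabrielov--Khovanskii \cite{GK} and Binyamini \cite{Bi}. Section \ref{pos} supplies equations of uniformly bounded degree, by vanishing theorems and the Arakelov inequality. Theorem \ref{main} is proved in Section \ref{opt}, and its consequences in Section \ref{char}.

\begin{notations}\label{not}
We write $X=\bar X\setminus S$, with $\bar X$ a projective manifold of dimension $n$ and $S$ a strict normal crossing divisor, and we put $d=\dim Z$. Let $\sW$ be the Deligne extension of $\W$. The polarization identifies it with its dual. The Griffiths line bundle $\sL$ is the product of the determinants of the distinct proper steps $F^p$ of the Hodge filtration of $\sW$, and $\deg(W)=\sL^{\dim W}.\bar W$. The local period map, with values in a flag manifold $\Fl$ of $\C^r$, is denoted by $\Phi$. Its fibres are discrete, so $n\leq r^2$.

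In Theorem \ref{shim} and in Theorem \ref{main} ii), $\bar X$ is a smooth toroidal compactification and $\W$ comes from the non-compact factors of the Lie algebra. Then $r\leq n^2+2n$, and $\sL$ is numerically equivalent to $\omega_{\bar X}(S)^2$ by \cite{Mu}. In Theorem \ref{orth}, $\sM$ is defined by a quadratic space over a totally real field, indefinite at exactly one place, and $\W$ is the weight two variation given by that place.

A sheaf is \emph{generated over} an open set if its global sections generate it at all points of this set. We often omit pullbacks from the notation. For volumes and multiplier ideals we refer to \cite{La}.
\end{notations}

\section{Subvarieties tangent to a foliation}\label{fol}

This section uses no Hodge theory.

\begin{assnot}\label{ass1}
Let $\bar B$ be a projective manifold, $B\subset\bar B$ a dense Zariski open subset, and $\sF\subset T_B$ an integrable algebraic subbundle, with annihilator $\sF^\perp\subset\Omega^1_B$. Let $Y_0\subset B$ be a subvariety of dimension $N$, let $\tilde Y_0$ be a desingularization of its closure, and let $Y\subset Y_0$ be a closed subset. We are given invertible sheaves $\sH$ and $\sA$ on $\bar B$, with $\sA$ nef, and $\Theta$ on $\tilde Y_0$, such that:
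\begin{enumerate}
\item[a.] $\sH$ and $\Omega^1_{\bar B}\otimes\sH$ are generated over $B$. Those global sections of the latter which lie in $\sF^\perp\otimes\sH$ generate this subbundle.
\item[b.] $Y$ is cut out in $Y_0$, as a set, by global sections of $\sH$.
\item[c.] $\Theta\otimes\sH^{-1}$, $\Theta\otimes\omega_{\tilde Y_0}^{-1}$ and $\Theta\otimes\sA^{-1}$ have non-zero sections on $\tilde Y_0$.
\end{enumerate}
For $e\geq1$, a subvariety $T\subset B$ is called \emph{$e$-tangent} if $\dim(T_{T,y}\cap\sF_y)\geq e$ at all its non-singular points $y$. It suffices to check this on a Zariski dense subset. Hence the Zariski closure of a connected $e$-dimensional submanifold of a leaf is $e$-tangent.
\end{assnot}

\begin{theorem}\label{tangent}
The maximal $e$-tangent subvarieties $T$ of $Y$ are finite in number, and
$$
\sum_T\sA^{\dim T}.\bar T\leq c_0(N)\cdot\vol(\Theta),\qquad c_0(N)=3^{N^2}(N+2)^{2N+1}.
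$$
\end{theorem}

Let $p:\G\to\bar B$ be the Grassmann bundle of $k$-planes in $T_{\bar B}$. The \emph{Gau{\ss} lift} of a closed subset $V\subset\bar B$ of pure dimension $k$ is the closure in $\G$ of the set of its tangent planes at non-singular points. Recall that effective cycles of bounded degree have convergent subsequences in the Chow variety. They then converge as currents, and their supports converge in the Hausdorff metric.

\begin{lemma}\label{limit}
Let $\hat V_\nu\subset\G$ be Gau{\ss} lifts converging to a cycle with support $\hat V$.
\begin{enumerate}
\item[a.] If $\hat T\subset\hat V$ is a subvariety and $(y,P)$ is a general point of $\hat T$, then $P$ contains the tangent space of $p(\hat T)$ at $y$. In particular, a component of $\hat V$ which is generically finite over its image is the Gau{\ss} lift of this image.
\item[b.] Let $\gamma_\nu\to\gamma$ be sections of an invertible sheaf on $\G$. Suppose that $\gamma$ vanishes at a point of $\hat V$, but on no component through this point. Then the point is a limit of zeros of $\gamma_\nu|_{\hat V_\nu}$.
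\end{enumerate}
\end{lemma}

\begin{proof}
a. Consider the vector valued holomorphic one-form $\vartheta$ on $\G$ given at $(y,P)$ by $dp$ modulo $P$. It vanishes on $\hat V_\nu$. Choose hermitian metrics and a K\"ahler form $\kappa$. The semipositive form $i\langle\vartheta\wedge\bar\vartheta\rangle\wedge\kappa^{k-1}$ has integral zero on each $\hat V_\nu$, hence on the limit cycle. So $\vartheta$ vanishes on a desingularization of $\hat V$. Some subvariety of this desingularization dominates $\hat T$, so $\vartheta$ vanishes on the non-singular locus of $\hat T$. Now apply generic smoothness to $\hat T\to p(\hat T)$.

b. Choose a small polydisc $\Delta^k\times\Delta'$ centred at the point, such that $\hat V$ misses $\bar\Delta^k\times\partial\Delta'$ and only components through the point meet the polydisc. For large $\nu$, both $\hat V_\nu$ and the limit cycle are branched coverings of $\Delta^k$ there. The norms of the $\gamma_\nu$ converge to the norm of $\gamma$, which vanishes at $0$ but not identically. By Hurwitz's theorem $\gamma_\nu|_{\hat V_\nu}$ has a zero in the polydisc for large $\nu$.
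\end{proof}

\begin{proof}[Proof of Theorem \ref{tangent}]
Fix non-zero sections $g$, $u$ and $v$ of $\Theta$, $\Theta\otimes\sH^{-1}$ and $\Theta\otimes\omega_{\tilde Y_0}^{-1}$. Let $U\subset Y_0$ be a dense open subset over which $\tilde Y_0$ is isomorphic to $Y_0$ and on which these sections have no zeros. Put
$$
R_h=g^{-h}\cdot H^0(\tilde Y_0,\Theta^h)\subset\sO(U)\quad\mbox{and}\quad h_i=2\cdot3^{i-1}(N+2),
$$
so that $h_{j+1}=2(h_1+\cdots+h_j+N+2)$. For $j+k=N$ and $f\in R_{h_1}\times\cdots\times R_{h_j}$ let
$$
V^\circ(f)=\{y\in U;\ f_1(y)=\cdots=f_j(y)=0,\ (df_1\wedge\cdots\wedge df_j)(y)\neq0\},
$$
and let $V(f)$ be its closure in $\bar B$. Since $f$ varies in a finite dimensional space, the $V(f)$ and their Gau{\ss} lifts have bounded degree in any fixed projective embedding. Let $\sC_k$ be the set of Hausdorff limits of sets $V(f)$, together with the empty set.

\begin{claim}\label{degree}
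A non-empty member of $\sC_k$ is algebraic of pure dimension $k$, and the $\sA$-degrees of its components add up to at most $(N+1)^Nh_1\cdots h_j\cdot\vol(\Theta)$.
\end{claim}

\begin{proof}
Such a set is the support of a limit cycle, and $\sA$ is nef. So it is enough to bound $\sA^k.V(f)$. The system $|\Theta^{h_i}|$ is free on $U$. After blowing up outside of $U$, its moving part $M_i$ is free, and $f_i$ defines a member of $|M_i|$. Each component of $V(f_1,\ldots,f_i)$ is a component of the proper intersection of this member with a component of $V(f_1,\ldots,f_{i-1})$. All classes involved are nef, hence
$$
\frac{\sA^k.V(f)}{h_1\cdots h_j}\leq\sA^k.\frac{M_1}{h_1}\cdots\frac{M_j}{h_j}\leq\Big(\sA+\sum_i\frac{M_i}{h_i}\Big)^N\leq\vol(\Theta^{j+1}).
$$
The last step holds since $(j+1)\Theta-\sA-\sum M_i/h_i$ is effective.
\end{proof}

\begin{claim}\label{descent}
For $k=N,\ldots,e$ there is a set $V_k\in\sC_k$ containing all maximal $e$-tangent subvarieties of $Y$ of dimension at most $k$.
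\end{claim}

\begin{proof}
We start with $V_N=\bar Y_0$. Assume that $V_k=\lim V(f^\nu)$ has been constructed and is not empty, and that $k>e$. Passing to a subsequence, the Gau{\ss} lifts $\hat V_\nu$ of the $V(f^\nu)$ converge to a cycle with support $\hat V$, and $p(\hat V)=V_k$.

The elements of $\Lambda=H^0(\bar B,\Omega^k_{\bar B}\otimes\sH^{k+1})$ are sections of a $p$-ample invertible sheaf on $\G$. They have no common zero over $B$. The set
$$
\Sigma=\{(y,P)\in\G;\ y\in Y,\ \dim(P\cap\sF_y)\geq e\}
$$
is cut out in $p^{-1}(Y_0)$ by elements of $\Lambda$. Indeed, take the forms $s\cdot\alpha_1\wedge\cdots\wedge\alpha_k$, with $s$ a section of $\sH$ and the $\alpha_i$ sections of $\Omega^1_{\bar B}\otimes\sH$, for which either $s$ vanishes on $Y$, or $\alpha_1,\ldots,\alpha_{k-e+1}$ annihilate $\sF$.

Consider the components of $\hat V\cap p^{-1}(B)$. Choose $\beta\in\Lambda$ vanishing on none of them. Choose $\gamma\in\Lambda$ vanishing on $\Sigma$, but on no component which is not contained in $\Sigma$. Finally choose $\beta_\nu\to\beta$ and $\gamma_\nu\to\gamma$ in $\Lambda$, general with respect to $\hat V_\nu$.

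For $\alpha\in\Lambda$ define a function on $U$ by
$$
J_\nu(\alpha)=v\,u^{k+1}g^{-k-2}\cdot\alpha\wedge df^\nu_1\wedge\cdots\wedge df^\nu_j.
$$
The poles of $df_i^\nu$ are bounded by $(h_i+1)\,{\rm div}(g)$. Thus $J_\nu(\alpha)\in R_{h_1+\cdots+h_j+N+2}$, and
$$
f^\nu_{j+1}:=J_\nu(\beta_\nu)\cdot J_\nu(\gamma_\nu)\in R_{h_{j+1}}.
$$
On $V^\circ(f^\nu)$, the function $J_\nu(\alpha)$ has the same divisor as the restriction of the form $\alpha$. By Bertini's theorem, each component of the divisor of $\beta_\nu\gamma_\nu$ on $\hat V_\nu\cap p^{-1}(B)$ meets the part over $V^\circ(f^\nu)$ and has multiplicity one. Its image therefore lies in $V(f^\nu,f^\nu_{j+1})$. We define $V_{k-1}$ as the limit of a subsequence of these sets.

Let $T\subset Y$ be maximal $e$-tangent with $\dim T<k$. Then $T\subset V_k$, so some subvariety $\hat T\subset\hat V$ maps onto $\bar T$. By Lemma \ref{limit} a), a general point $(y,P)$ of $\hat T$ lies in $\Sigma$. There are two cases.

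If $(y,P)$ is not isolated in $\hat V\cap p^{-1}(y)$, then $\beta$ has a zero on this fibre, by relative ampleness. Lemma \ref{limit} b) gives $y\in V_{k-1}$.

Otherwise, each component of $\hat V$ through $(y,P)$ contains $\hat T$ and is generically finite over its image. It is therefore the Gau{\ss} lift of a $k$-dimensional variety containing $T$. By the maximality of $T$, its part over $B$ is not contained in $\Sigma$. So $\gamma$ vanishes at $(y,P)$, but on no component through this point, and Lemma \ref{limit} b) again gives $y\in V_{k-1}$.

Thus $T\subset V_{k-1}$.
\end{proof}

If $T$ has dimension $k$, then $\bar T$ is a component of $V_k$. Since $h_1\cdots h_j\leq3^{N^2}(N+2)^N$, the theorem follows from Claim \ref{degree} by summing over $k$.
\end{proof}

\section{Hodge bundles and bundles of frames}\label{pos}

We keep the Notations \ref{not} and put $m=n^2+n+1$. Let $\bar Z\to\bar X$ be a desingularization of the closure of $Z$, such that the reduced preimage $S_{\bar Z}$ of $S$ has strict normal crossings. We will use four known results.
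\begin{enumerate}
\item[(P1)] The smallest non-zero step $\sE$ of the Hodge filtration of the Deligne extension of a polarized real variation, with unipotent local monodromies, is nef (Fujita, Zucker, Kawamata; see \cite{FF}).
\item[(P2)] For such an $\sE$ and for a nef and big invertible sheaf $\sN$, one has $H^1(\bar X,\omega_{\bar X}\otimes\sE\otimes\sN)=0$ (Suh, Wu; see \cite{Wu1}, and \cite{Wu2} for real coefficients).
\item[(P3)] The augmented base locus of $\sL$ lies in $S$, so $\deg(W)\geq1$ for all $W\subset X$. The sheaf $\omega_{\bar Z}(S_{\bar Z})^{a_0}\otimes\sL^{-1}$ is pseudoeffective, if the curvature form of $\sL$ defines a metric of holomorphic sectional curvature at most $-1/a_0$ \cite[\S1.2 and \S2.4]{Br}.
\item[(P4)] If $\sN$ is nef and invertible, then $\omega_{\bar X}\otimes\sL^m\otimes\sN$ is generated over $X$ and separates the points of $X$. Likewise $\omega_{\bar Z}\otimes\sL^m$ has a non-zero section. Given (P3), this is Koll\'ar's version of the Angehrn--Siu theorem \cite[5.8 and 5.9]{Ko}.
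\end{enumerate}
By \cite{Br} one may take $a_0=w^2r/4$ in (P3), where $w$ is the length of the Hodge filtration. Shifting the Hodge types of the irreducible complex summands makes $w<r$ and does not change the numerical class of $\sL$. So we can take $a_0=r^3$. In case iii) of Theorem \ref{main} we can take an absolute constant $a_0\geq1$, since every tangent vector of a domain of type IV of dimension at least two is tangent to a standard bidisc.

The sheaves $\det F^p$, and the non-zero ones among the $(F^p/F^{p+1})\otimes\det F^{p+1}$, are the smallest steps of the Hodge filtrations of exterior powers of $\W$. Hence $\sL$ is nef, and $\sW\otimes\sL$ has a filtration with quotients $\sE\otimes\sN$, where $\sE$ is as in (P1) and $\sN$ is nef and invertible. In particular $\sW\otimes\sL$ is nef. Put
$$
\sP=\big(\omega_{\bar X}(S)\otimes\sL^m\big)^{n+2}\quad\mbox{and}\quad a=(m+1)(n+3)\,a_0.
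$$
In all cases of Theorem \ref{main}, either $Z=X$ or $\omega_{\bar X}(S)^2\equiv\sL$. So (P3) shows that
\begin{equation}\label{arakelov}
\omega_{\bar Z}(S_{\bar Z})^a\otimes\sP^{-1}\otimes\sL^{-m}\mbox{ is pseudoeffective on }\bar Z.
\end{equation}

\begin{lemma}\label{gen} \
\begin{enumerate}
\item[a.] For $\sN$ nef and invertible, the global sections of $\sP\otimes\sL^{-1}\otimes\sN$ generate the one-jets at all points of $X$.
\item[b.] $\sW\otimes\sP(-S)$ is generated over $X$.
\item[c.] $T_{\bar X}(-\log S)\otimes\sP^{2n-1}$ is generated over $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sK=\omega_{\bar X}\otimes\sL^m$, and let $\mathfrak a$ be the ideal defined by the sections of $\sK$ vanishing at a point $x\in X$. By (P4), $x$ is isolated in its zero set. So the multiplier ideal $\sJ=\sJ(\mathfrak a^{n+1})$ is trivial in a punctured neighborhood of $x$, and $\sJ\subset\sJ(\mathfrak m_x^{n+1})=\mathfrak m_x^2$.

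Take a log resolution of $\mathfrak a$ and $S$, on which $\mathfrak a$ becomes $\sO(-E)$. The sheaf $\sK(-E)$ is nef there, and Deligne extensions commute with this pullback. By (P2) and the Leray spectral sequence,
$$
H^1(\bar X,\omega_{\bar X}\otimes\sE\otimes\sN\otimes\sL\otimes\sK^{n+1}\otimes\sJ)=0.
$$
This applies to $\sE=\sO_{\bar X}$ and, by the filtration above, it holds with $\sW\otimes\sL$ in place of $\sE$. In both cases $\omega_{\bar X}\otimes\sE\otimes\sN\otimes\sL\otimes\sK^{n+1}$ therefore generates one-jets at $x$. As $\sP=\omega_{\bar X}\otimes\sL^m\otimes\sK^{n+1}((n+2)S)$, we get a) and b).

By a), the forms $s\,dt-t\,ds$ generate $\Omega^1_{\bar X}\otimes\sP^2$ over $X$. By (P4), $\sP\otimes\omega_{\bar X}(S)^{-1}$ is generated over $X$. Part c) follows, since $T_{\bar X}(-\log S)=\Omega^{n-1}_{\bar X}(\log S)\otimes\omega_{\bar X}(S)^{-1}$.
\end{proof}

For $1\leq j\leq r$ let $\pi:\bar B\to\bar X$ be the projective completion of the vector bundle $\sW^{\oplus j}$, so that $\pi_*\sO(1)=\sO_{\bar X}\oplus(\sW^\vee)^{\oplus j}$. Let $B$ be the open set of points $(x;v_1,\ldots,v_j)$ with $x\in X$ and with $v_1,\ldots,v_j\in\sW_x$ linearly independent. The Gau{\ss}--Manin connection defines a foliation $\sF$ on $B$. We put $\sR=\sO(1)\otimes\sP$.

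\begin{assumptions}\label{ass2}
Let $q\geq2$. Let $\sG$ be a subbundle of $\sW|_{\bar Z}$ of rank $s\geq j$, such that $\sG\otimes\sP^q$ is generically generated by global sections. Let $Y_0$ be the intersection of $B$ with the image of the vector bundle $\sG^{\oplus j}$. It is a subvariety of dimension $N=d+sj$. Let $Y\subset Y_0$ be cut out by global sections of $\sR^q$.
\end{assumptions}

\begin{proposition}\label{frames}
For $e\geq1$ the maximal $e$-tangent subvarieties $T$ of $Y$ satisfy
$$
\sum_T\deg\big(\overline{\pi(T)}\big)\leq c_0(N)\cdot(4aq^2N)^N\cdot\vol(Z).
$$
\end{proposition}

\begin{proof}
We verify the Assumptions \ref{ass1} for $\sH=\sR^q$ and $\sA=\sO(1)\otimes\sL^2$. By Lemma \ref{gen} the sections of $\sR$ define an immersion of $B$. So $\sR$ and $\Omega^1_{\bar B}\otimes\sR^2$ are generated over $B$. In a local frame of $\sW$, with fibre coordinates $y_\mu$, the bundle $\sF^\perp$ is spanned by the components $dy_\mu+\sum\theta_{\mu\lambda}y_\lambda$ of the $\sW$-valued forms $\nabla v_i$. These have poles of order at most two along the hyperplane at infinity and at most one along $\pi^{-1}(S)$. Contracting the $\nabla v_i$ with sections of $\sW^\vee\otimes\sP(-S)$ gives global sections of $\Omega^1_{\bar B}\otimes\sR^2$ which generate $\sF^\perp\otimes\sR^2$. This proves \ref{ass1} a), and b) is assumed.

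For $\tilde Y_0$ take the projective completion of $\sG^{\oplus j}$ over $\bar Z$. Its canonical sheaf is $\sO(-sj-1)\otimes\omega_{\bar Z}\otimes(\det\sG)^{-j}$. Let
$$
\Theta=\sR^q\otimes\sP^{qsj}\otimes\omega_{\bar Z}\otimes\sL^m.
$$
The sheaves $\sO(1)$, $\omega_{\bar Z}\otimes\sL^m$, $\det\sG\otimes\sP^{qs}$ and $\sP\otimes\sL^i$, for $i\geq-1$, all have non-zero sections on $\tilde Y_0$. This gives \ref{ass1} c).

The sheaf $\sO_{\bar Z}\oplus(\sG^\vee)^{\oplus j}$ injects into a sum of $sj+1$ copies of $\sP^q$. Hence
$$
h^0(\tilde Y_0,\Theta^\nu)\leq\binom{q\nu+sj}{sj}\cdot h^0\big(\bar Z,(\sP^{q^2+q+qsj}\otimes\omega_{\bar Z}\otimes\sL^m)^\nu\big).
$$
Together with \eqref{arakelov} this yields
$$
\vol(\Theta)\leq\binom Nd\,q^{sj}\,(2aq^2N)^d\cdot\vol(Z)\leq(4aq^2N)^N\cdot\vol(Z).
$$
Finally, $\sO(1)\otimes\sL$ is nef and $\pi$-ample. For $k=\dim\pi(T)$ one finds
$$
\sA^{\dim T}.\bar T\geq(\sO(1)\otimes\sL)^{\dim T-k}.\sL^k.\bar T\geq\deg\big(\overline{\pi(T)}\big),
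$$
and Theorem \ref{tangent} applies.
\end{proof}

\section{Families of weakly optimal subvarieties}\label{opt}

Let $C$ be an irreducible analytic subset of a small open set of $X$, and let $W$ be its Zariski closure. If $\Phi(C)$ lies in an algebraic subset $D'$ of $\Fl$, then
\begin{equation}\label{AS}
\delta(W)\leq\dim D'-\dim C.
\end{equation}
This is the Ax--Schanuel theorem of Bakker and Tsimerman \cite[Theorem 1.1]{BT}, applied over the non-singular locus of $W$ to $W\times(D'\cap\cD_W)$. In particular, $\cD_W$ is the Zariski closure of the periods of a branch of $W$. We also need a standard fact on monodromy.

\begin{lemma}\label{normal}
If a subvariety $W_1\subset W'$ contains a very general point of $W'$, then $H_{W_1}$ is normal in $H_{W'}$.
\end{lemma}

\begin{proof}
Let $W'_0$ be the non-singular locus of $W'$. By stratifying Hilbert schemes one obtains countably many algebraic families $\mathcal Z\to I$ of locally closed subsets of $W'_0$, with the following properties. Each is a topological fibre bundle with non-singular connected base and fibres, and each subvariety meeting $W'_0$ is the closure of some fibre. A subvariety through a very general point occurs in a family which dominates $W'_0$. For such a family the image of $\pi_1(\mathcal Z)$ has finite index in $\pi_1(W'_0)$, and it normalizes the image of the fundamental group of the fibre.
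\end{proof}

Let $B$ be one of the frame bundles of Section \ref{pos}. A local flat frame gives a holomorphic submersion $\varphi$ from an open subset of $B$ to $\C^{rj}$, whose fibres are the local leaves of $\sF$. The next proposition is a variant of the arguments used in \cite{DR}, \cite{BD} and \cite{BU}.

\begin{proposition}\label{fibre}
Let $W$ be weakly optimal in $Z$, of dimension $e>0$. Let $Y\subset B\cap\pi^{-1}(Z)$ be closed, and let $C\subset Y$ be a horizontal lift of a small connected open subset of the non-singular locus of $W$. Assume that, near $C$, the map $\Phi\circ\pi$ sends each fibre of $\varphi|_Y$ into an algebraic subset of $\Fl$ of dimension at most $\dim\cD_W$.

Then $C$ lies in a maximal $e$-tangent subvariety $T$ of $Y$, and $W$ is a fibre of the closure $W'$ of $\pi(T)$ in $X$.
\end{proposition}

\begin{proof}
The Zariski closure of $C$ is $e$-tangent, so $T$ exists. Let $C_1$ be an irreducible analytic subset of a fibre of $\varphi|_Y$ near $C$, and let $W_1\subset Z$ be the Zariski closure of $\pi(C_1)$. By \eqref{AS},
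\begin{equation}\label{near}
\delta(W_1)\leq\delta(W)+e-\dim C_1.
\end{equation}
As $W$ is weakly optimal, $C$ lies in no such $C_1$ of larger dimension. So near a general point $b\in C$, the fibre of $\varphi|_Y$ through $b$ is $C$. Let $T_b$ be a small irreducible branch of $T$ at $b$ containing the germ of $C$. The fibres of $\varphi|_{T_b}$ have dimension at most $e$ by semicontinuity, and at least $e$ since $T$ is $e$-tangent. Let $W'_b$ be a branch of $W'$ containing $\pi(T_b)$.

For a very general point $b_1\in T_b$, let $C_1$ be the germ of its fibre, and define $W_1$ as above. Then $\delta(W_1)\leq\delta(W)$ by \eqref{near}, and $H_{W_1}$ is normal in $H_{W'}$ by Lemma \ref{normal}. There are only finitely many connected normal subgroups. By Baire's theorem one of them, say $N$, occurs for a non-meagre set of points $b_1$. Write
$$
\cD_{W'}=\cD_N\times\cD'',
$$
where the first factor is the flag manifold of $N$, and let $\Phi'':W'_b\to\cD''$ be the second component of $\Phi$. At the points $b_1$ of this non-meagre set, $d(\Phi''\circ\pi)$ vanishes on the kernel of $d(\varphi|_{T_b})$. By analyticity the same is true at the general point of $T_b$. So the general fibre of $(\varphi,\Phi''\circ\pi)$ on $T_b$ has dimension $e$, and the fibre through $b$ has dimension at least $e$ at $b$. This means that $\Phi''$ is constant on $\pi(C)$.

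Fix one of these points $b_1$ such that $\Phi''$ has maximal rank at $\pi(b_1)$. Since $\Phi''$ is constant on a branch of $W_1$ there, its general fibre has dimension at least $\dim W_1$. The same then holds for every component of every fibre. Let $C_2$ be such a component containing $\pi(C)$ near $\pi(b)$, and let $W_2\supset W$ be its Zariski closure. By \eqref{AS},
$$
\delta(W_2)\leq\dim\cD_N-\dim C_2\leq\dim\cD_N-\dim W_1=\delta(W_1)\leq\delta(W).
$$
Weak optimality forces $W_2=W$. So $\dim C_2=e$, all these inequalities are equalities, and $\dim\cD_W=\dim\cD_N$. As $\Phi''$ is constant on $\pi(C)$, the variety $\cD_W$ lies in an orbit of $N$. It is therefore equal to this orbit.
\end{proof}

To apply this we need to know which $\cD_W$ can occur.

\begin{lemma}\label{list} \
\begin{enumerate}
\item[a.] Up to translation by $\GL_r(\C)$ there are at most $\exp(Cr^3)$ possibilities for $\cD_W\subset\Fl$. Each is cut out by quadrics in the Pl\"ucker embedding of $\Fl$.
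\item[b.] In case iii) of Theorem \ref{main}, regard $\cD_W$ as a subvariety of the period quadric $Q\subset\PP^{r-1}$, and let $\Pi$ be its linear span. Then $\dim(\Pi\cap Q)=\dim\cD_W$. In particular $\cD_W$ is a linear space or a non-singular quadric.
\end{enumerate}
\end{lemma}

\begin{proof}
a. The image $H$ of $H_W(\C)$ in $\GL_r(\C)$ is connected and semisimple. Up to conjugation it is determined by a root system of rank less than $r$, and by at most $r$ highest weights with coordinates less than $r$. The Hodge flag at a general point of $W$ is defined by a cocharacter normalizing $H$. Conjugating in the normalizer of $H$, we move this cocharacter into a fixed maximal torus of the normalizer. The flag is then one of at most $r^r$ coordinate flags. This gives the count.

The stabilizer of the flag in $H$ is parabolic. So in the projective space of $\bigotimes_p\bigwedge^{\rk F^p}\C^r$, the variety $\cD_W$ is the orbit of a highest weight line. Such an orbit is cut out by quadrics, by a theorem of Kostant (see \cite{Li}).

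b. The Lie algebra $\mathfrak h$ of $H$ is graded by the Hodge decomposition, with degrees $-1$, $0$ and $1$ only. The vector space underlying $\Pi$ is the $\mathfrak h$-module generated by the line $F^2$, that is
$$
F^2\oplus\mathfrak h^{-1}F^2\oplus\mathfrak h^{-1}\mathfrak h^{-1}F^2.
$$
The middle term has dimension $\dim\cD_W$. If the last term is zero, then $\cD_W=\Pi$. Otherwise it is the line of type $(0,2)$, which pairs non-trivially with $F^2$. Then $\dim\Pi=\dim\cD_W+1$ and $\Pi\not\subset Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We start with i) and ii). Take $j=s=r$, $\sG=\sW$ and $q=r^2$. By means of the polarization, a point of $B$ over $x$ is an isomorphism $\sW_x\to\C^r$. For each $D'\subset\Fl$ in the list of Lemma \ref{list} a), let $Y_{D'}$ be the set of those isomorphisms, with $x\in Z$, which send the Hodge flag into $D'$.

The Pl\"ucker coordinates of the image flag are sections of $\sO(\ell)\otimes\sL^{-1}$, where $\ell=\sum\rk F^p\leq r^2/2$. The equations of $Y_{D'}$ in $Y_0$ are quadratic in them. Multiplying by sections of $\sO(q-2\ell)\otimes\sP^q\otimes\sL^2$, which is generated over $B$, we obtain sections of $\sR^q$. So the Assumptions \ref{ass2} hold, with $N\leq2r^2$.

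Let $Z_1,\ldots,Z_t$ be the closures of the sets $\pi(T)$, where $T$ is maximal $e$-tangent in some $Y_{D'}$ and $1\leq e\leq d$. The number $a$ is bounded by a polynomial in $r$. So Proposition \ref{frames} bounds their total degree by $\exp(Cr^4)\cdot\vol(Z)$.

A weakly optimal $W$ lifts horizontally, near a general point, to the set $Y_{D'}$ for which $D'$ is a translate of $\cD_W$. On each fibre of $\varphi|_{Y_{D'}}$ the periods lie in a translate of $D'$. By Proposition \ref{fibre}, $W$ is a fibre of some $Z_k$.

\medskip
In case iii) we have $d=n$, and we use only a bounded part of the frame bundle. For $2\leq j\leq d+\delta+2$, consider the subspace of the generic fibre of $\sW$ spanned by the derivatives of order less than $j$ of sections of $F^2$. On a suitable blowing up $\bar Z\to\bar X$ it extends to a subbundle $\sG$ of $\sW$, of rank $s\leq\binom{d+j-1}{d}$. We keep only those $j$ for which $s\geq j$, and we put $q=2dj$.

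Let $g$ be a non-zero section of $\sP$. If $w$ is a global section of $\sW\otimes\sP^i$, and $\xi$ one of $T_{\bar X}(-\log S)\otimes\sP^{2d-1}$, then $g^{i+1}\nabla_\xi(w/g^i)$ is a global section of $\sW\otimes\sP^{i+2d}$. Starting with a non-zero section of $F^2\otimes\sP$ and using Lemma \ref{gen}, we see that $\sG\otimes\sP^q$ is generically generated. Let
$$
Y_j=\{(x;v_1,\ldots,v_j)\in Y_0;\ F^2_x\subset\langle v_1,\ldots,v_j\rangle\}.
$$
It is defined by $v_1\wedge\cdots\wedge v_j\wedge F^2=0$. Contracting with sections of $\bigwedge^{j+1}\sW^\vee\otimes\sP^{j+1}$ and of $F^2\otimes\sP$ gives equations in $\sO(j)\otimes\sP^{j+2}$, hence in $\sR^q$. So the Assumptions \ref{ass2} hold, with $a$, $q$ and $N$ bounded in terms of $d$ and $\delta$. We define the $Z_k$ as before, and Proposition \ref{frames} bounds their total degree.

Let $W$ be weakly optimal with $\delta(W)\leq\delta$, and let $j-1$ be the dimension of the span $\Pi$ of $\cD_W$. By Lemma \ref{list} b), $j\leq d+\delta+2$. At a general point $x\in W$, the vector space underlying $\Pi$ is spanned by the derivatives of $F^2$ along $W$ of order less than $j$. It is therefore contained in the fibre of $\sG$ at any point of $\bar Z$ over $x$. A flat basis of this space gives a horizontal lift $C\subset Y_j$.

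On a nearby fibre of $\varphi|_{Y_j}$ the periods lie in $\Pi'\cap Q$, for a linear space $\Pi'$ close to $\Pi$. By semicontinuity and by Lemma \ref{list} b), $\dim(\Pi'\cap Q)\leq\dim\cD_W$. So Proposition \ref{fibre} applies again.
\end{proof}

\section{A characterization of special subvarieties, and the Hodge locus}\label{char}

Before deducing the remaining statements of the introduction, let us see in which respects the bound cannot be improved.

\begin{remarks}\label{sharp} \
\begin{enumerate}
\item[1.] Under an \'etale covering of degree $k$ of a non-singular $Z$, both $\vol(Z)$ and the total degree of the special divisors are multiplied by $k$. Passing to higher level thus shows that no bound growing more slowly than $\vol(Z)$ can hold in Theorem \ref{orth}.
\item[2.] There is no bound linear in $\deg(Z)$, even for fixed $\sM$. Extend an indefinite quaternion division algebra over $\Q$ to a totally real cubic field, and let $\sM$ be an associated compact Shimura threefold. It contains no weakly special surface, and it contains rigid special curves $W$ of arbitrarily large degree. Such a curve imposes at most $\nu\deg(W)+1$ conditions on $H^0(\sM,\omega_\sM^\nu)$, whose dimension grows like $\nu^3$. So $W$ lies in a surface $Z$ with $\deg(Z)=O(\deg(W)^{1/2})$.
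\end{enumerate}
\end{remarks}

\begin{proof}[Proof of Theorem \ref{shim}]
A maximal weakly special subvariety $W\subset Z$ of positive dimension is weakly optimal. By Theorem \ref{main} ii) it is a fibre of some $Z_k$, so $\cD_{Z_k}=\cD_W\times\cD''$. If $W\neq Z_k$, then
$$
\dim\cD_{Z_k}\geq\dim Z_k>\dim W=\dim\cD_W.
$$
So $\dim\cD''>0$, and the smallest weakly special subvariety containing $Z_k$ shows that $W$ is not rigid. Hence the rigid $W$ occur among the $Z_k$.

If $Z$ contains a special divisor and is not special, then it is not weakly special. All its special divisors are then maximal weakly special subvarieties, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orth}]
We may assume that $Z$ contains a special divisor. As above $\delta(Z)>0$, and each $W_i$ is weakly optimal of defect zero. Apply Theorem \ref{main} iii) with $X=Z$ and $\delta=0$. Each $W_i$ is a fibre of some $Z_k$, which is either $W_i$ or $Z$. In the second case $\cD_Z$ would be a product of two varieties of positive dimension. But by Lemma \ref{list} b) it is a linear space or a non-singular quadric, of dimension at least three. So the $W_i$ occur among the $Z_k$.

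For $d=2$, the number $|e(\tilde W_i)|$ is once or twice the degree of $F^2$ on $W_i$ \cite[\S1]{MVZ}, hence at most $\deg(W_i)$. If $\omega_{\bar Z}(S_{\bar Z})$ is nef, then $\vol(Z)\leq3e(Z)$ by the logarithmic Miyaoka--Yau inequality \cite{Mi}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{level}]
Let $W$ be a component of the positive dimensional Hodge locus, and let $x\in W$ be a general point. Near $x$, both this locus and $\Phi^{-1}(\cD_W)$ coincide with $W$. In particular $\cD_W\neq\cD_X$ and $\delta(W)\leq\delta(X)$.

Suppose that $\delta(W)=\delta(X)$; we use the density argument of \cite{BKU}. The set $\Phi^{-1}(\cD_W)$ has the expected dimension at $x$. So for $g\in H_X(\Q)$ close to $1$, the set $\Phi^{-1}(g\cD_W)$ has a component of dimension at least $\dim W$ passing close to $x$. The translates by $g$ of the exceptional Hodge tensors of $W$ are Hodge tensors on this component, so it lies in $W$. It follows that $g\cD_W=\cD_W$. These $g$ are Zariski dense in $H_X$, which contradicts $\cD_W\neq\cD_X$. Hence $\delta(W)<\delta(X)$.

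A subvariety $W'$ strictly containing $W$ is Hodge generic. Its monodromy group is non-trivial, semisimple, and normal in the generic Mumford--Tate group. By the simplicity assumption $H_{W'}=H_X$, and this group is almost simple over $\Q$. So $\delta(W')\geq\delta(X)>\delta(W)$, and $W$ is weakly optimal. Moreover $W$ is not a fibre of such a $W'$, since $\cD_W$ is neither a point nor $\cD_X$. Thus $W$ is one of the $Z_k$ in Theorem \ref{main} i).
\end{proof}

\end{document}
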